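\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title[Pachner moves for hyperbolic $3$--manifolds]{A polynomial bound on Pachner moves\\ for closed hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any two triangulations of a closed orientable hyperbolic $3$--manifold, each with at most $n$ tetrahedra, are related by at most $Cn^d$ Pachner moves. The constants $C$ and $d$ do not depend on the manifold. The moves are read off from the Ricci flow.
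\end{abstract}

\maketitle

\section{Introduction}

Manifolds are oriented, and homeomorphisms preserve orientation.

\begin{definition}
A \emph{triangulation} of a closed $3$--manifold is a description of it by finitely many tetrahedra with faces identified in pairs, taken up to isomorphism. A \emph{Pachner move} is a $1$--$4$ move, a $2$--$3$ move, or the inverse of one of these.
\end{definition}

Given a triangulated closed hyperbolic $3$--manifold, Manning \cite{Man}, following Casson, constructs the hyperbolic structure and a homeomorphism onto the geometric model. The homeomorphism is found by listing subdivisions until two of them match, with no estimate of how complicated it has to be. We show that it always has a description of polynomial length.

\medskip
\noindent\textbf{Theorem \ref{th:main}.} \emph{There are constants $C$ and $d$ such that any two triangulations of a closed orientable hyperbolic $3$--manifold, each with at most $n$ tetrahedra, are related by at most $Cn^d$ Pachner moves.}
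\medskip

This makes the Hauptvermutung effective for these manifolds.

\medskip
\noindent\textbf{Corollary \ref{co:main}.} \emph{Two such triangulations have isomorphic subdivisions with at most $2^{p(n)}$ tetrahedra, for a universal polynomial $p$.}

\subsection{Context}

Kuperberg \cite{Kup} showed that the homeomorphism problem for closed oriented $3$--manifolds is elementary recursive, and Scull \cite{Scu} gave the running time $2^{2^{n^{O(n)}}}$ for hyperbolic manifolds. Less has been published about the homeomorphism itself; see \cite[\S4]{LacS}. For the $3$--sphere, Mijatovi\'c \cite{Mij1} and King \cite{King} proved bounds of $2^{O(n^2)}$ moves. For fibre-free Haken manifolds Mijatovi\'c \cite{Mij2} obtained a tower of exponentials of exponential height. Kalelkar and Phanse \cite{KP} treat geometric triangulations, with a bound depending on the edge lengths. For link diagrams, Lackenby \cite{LacR} has proved a polynomial bound on Reidemeister moves, in which the polynomial depends on the link type.

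Theorem \ref{th:main} needs no incompressible surface, and its polynomial is the same for all manifolds. It gives polynomial certificates of homeomorphism that can be checked without any geometry. It does not give a polynomial time method of finding the moves, and we do not estimate $d$.

\subsection{Outline}

Ricci flow carries a metric built from the triangulation towards the hyperbolic metric, and the thick part has a triangulation of polynomial size at all times. There are two obstacles to turning this into a sequence of moves.

First, we have no control of the thin part. In a hyperbolic manifold it can be traded for balls and solid tori, and Sections \ref{sec:spines}--\ref{sec:balls} show that the trade is cheap. The solid tori may be glued in with exponentially large twists. We carry these as symbolic weights, and remove them at the very end by a network flow argument. Section \ref{sec:flow} follows the thick part along the flow.

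Second, the flow may wait a very long time for an event in the thin part. In Section \ref{sec:restart} we restart it when it stalls, and show that either the volume drops by a definite amount or the hyperbolic metric has essentially been reached. Section \ref{sec:main} assembles the proof.

Several of the tools have well known sources. Simplification by normal spheres goes back to Kneser, Matveev \cite{Mat}, Casson and Jaco--Rubinstein \cite{JR}. Handling exponential surfaces through their parallel pieces is the idea of Agol--Hass--Thurston \cite{AHT} and Lackenby \cite{LacC}. Section \ref{sec:cyl} is guided by Brock's coarse model of the Weil--Petersson metric \cite{Bro}, by disc surgery as in \cite{MM}, and by chains of compression bodies as in \cite{BV}. The covering arguments in Section \ref{sec:flow} are Gromov's \cite{Gro}, used as in \cite{B3MP}. Section \ref{sec:restart} adapts the exchange and round-off trick of Meeks and Yau.

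\section{Spines and weighted triangulations}\label{sec:spines}

In every statement a parameter $n$ is understood. A quantity is \emph{small} if it is bounded by a polynomial in $n$, and \emph{exponential} if its logarithm is small. The polynomials in a conclusion depend only on those in the hypotheses. A complex is small if it has a small number of cells. \emph{Bounded} means bounded by a constant independent of $n$ and of the manifold.

We write $T\sim T'$ if a small number of Pachner moves relates $T$ to $T'$. Stellar subdivisions in order of decreasing dimension show that a small $T$ is $\sim$ to its barycentric subdivision, so we may assume it is simplicial. We use two standard facts.

\begin{itemize}
\item Triangulations of a compact manifold which agree on the boundary are related by interior Pachner moves \cite{Cas}. So a local modification taken from a fixed finite list costs a bounded number of moves.
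\item (\emph{Untangling} \cite{MSTW}.) Two small triangulations of a compact surface which agree on the boundary have a small common subdivision, or \emph{overlay}, after one of them is moved by a homeomorphism fixing the boundary.
\end{itemize}

\subsection{Spines}

A \emph{spine} of a closed manifold $M$ is a polyhedron $Q$ of dimension at most $2$ whose regular neighbourhood has a union of balls as complement. A triangulation \emph{carries} $Q$ if it collapses onto $Q$ once an open tetrahedron is removed from each component of $M-Q$. To \emph{puncture} $Q$ is to remove an open triangle separating two different components.

\begin{lemma}\label{lem:spine}
A spine with a small triangulation is carried by a small triangulation of $M$. The $\sim$--class of the latter depends only on the homeomorphism type of $(M,Q)$, and is unchanged by collapsing or puncturing $Q$.
\end{lemma}

\begin{proof}
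Consider decompositions of $M$ into embedded balls, with the union of the boundary spheres triangulated and each ball coned. A shellable ball with $k$ tetrahedra can be replaced by the cone on its boundary in $k$ moves \cite{Lic}. Triangulated discs are shellable, so the suspension of a disc is shellable, as is the union of two coned balls meeting in a disc. Hence at small cost we may retriangulate a disc between two balls, or merge two balls which meet in a disc. By untangling in each two-dimensional stratum, the class of a small decomposition depends only on its homeomorphism type. Here we use that a homeomorphism of a stratum fixing its boundary extends over $M$, first over a regular neighbourhood and then by coning.

A triangulation of $Q$ gives such a decomposition, with one handle for each simplex and with the complementary balls. A suitable triangulation of the handles carries $Q$. Conversely, suppose $T$ carries $Q$. Its second derived subdivision is the decomposition with one handle for each simplex of $T$. Each elementary collapse merges two handles, in turn, into a complementary ball, and we arrive at the decomposition given by $Q$. Collapsing and puncturing $Q$ are also sequences of merges. So is the passage from a subdivision of $Q$ back to $Q$. Finally, two small triangulations of $Q$ have a small common subdivision after a homeomorphism of $(M,Q)$, again by untangling.
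\end{proof}

In particular we may insert or delete a product collar along a surface, and in a product over a disc we may add or delete vertical walls and horizontal levels.

\subsection{Weights}

Fix a triangulated torus with basis $\mu,\lambda$, a triangulated solid torus $V_0$ with this boundary and meridian $\mu$, and a triangulated product $\Theta$ realising the Dehn twist about $\lambda$. For $k\in\mathbb Z$, the \emph{plug of weight $k$} is $V_0$ with $|k|$ layers $\Theta^{\pm1}$ attached, so that its meridian is $\mu+k\lambda$. A \emph{weighted triangulation} is a triangulation with some distinguished disjoint plugs. It is called small if the part outside the plugs is small; the weights may be large.

\begin{definition}
A \emph{relation} is a pair $T,T'$ of small weighted triangulations with the following data. Some plugs of $T$ are matched with plugs of $T'$, and are said to \emph{persist}; matched plugs must have equal weights. The remaining plugs are divided into groups. Each group is either \emph{free} or is subject to an equation
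\[(\text{sum of its weights in }T)-(\text{sum of its weights in }T')=c,\]
where $|c|$ is small. We require that the given weights satisfy these conditions. We also require that, for \emph{all} integer weights $k_i$ which satisfy them, the two triangulations are related by a number of moves polynomial in $n+\sum|k_i|$. We write $T\approx T'$ if a small chain of relations joins $T$ to $T'$.
\end{definition}

\begin{lemma}\label{lem:flux}
If $T\approx T'$ and neither has plugs, then $T\sim T'$.
\end{lemma}

\begin{proof}
Form a directed graph with a vertex for each group in the chain, identifying all the free groups. Each plug gives an edge from the group which creates it to the group which destroys it. The weights are an integer flow, and the equations prescribe a small divergence at every vertex. (At the free vertex it is determined by the others.) Subtracting circulations, we get an integer flow with the same divergences supported on a forest. Its values are at most the sum of the absolute divergences. With these new weights every relation in the chain costs a small number of moves.
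\end{proof}

\begin{remark}\label{rem:sum}
Connected sum is well defined on $\approx$--classes. Indeed, keep one summand inside a tetrahedron of the other, and move it to a neighbouring tetrahedron, at bounded cost, whenever it is in the way. A weighted triangulation containing a separating simplicial sphere disjoint from the plugs is $\approx$ to the sum of the two capped pieces. This follows from Lemma \ref{lem:spine}, since both reduce to the spine formed by the two $2$--skeleta and an arc.
\end{remark}

\section{Cylinders and compression bodies}\label{sec:cyl}

Here $\sim$ and $\approx$ are applied to pieces with boundary. This means that one piece may be substituted for the other in any small closed triangulation, respectively weighted triangulation.

\subsection{Direct cylinders}

Let $h\colon A\to B$ be a homeomorphism of closed triangulated surfaces. Let $\|h\|\ge1$ be the largest factor by which $h$ or $h^{-1}$ stretches the edge length of a free homotopy class. This norm is submultiplicative. An overlay of $h(A)$ and $B$ gives a \emph{direct cylinder} for $h$: glue $A\times I$ to $B\times I$ along the overlay, and cone the cells.

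\begin{lemma}\label{lem:direct}
If $A$, $B$ and $\|h\|$ are small, the isotopy class of $h$ has a small direct cylinder. Two consecutive small direct cylinders are $\sim$ to any small direct cylinder for the composite class.
\end{lemma}

\begin{proof}
The first claim is untangling if the genus $g$ is zero. Otherwise untangling reduces it to the case where $A=B$ is a standard surface of constant curvature and bounded geometry, with a chain of $2g$ short geodesics. The geodesic representatives of their images have small length and again form a chain. The complement of a chain is a disc, and we extend over it by untangling.

For the second claim, untangle inside each triangle of the middle surface. All the triangulations involved now have a small overlay, and Lemma \ref{lem:spine} turns the two cylinders into one. It remains to compare direct cylinders for isotopic maps. If the maps differ only in a disc, deleting all walls over that disc gives homeomorphic spines. So let $\phi$ be isotopic to the identity and have small overlay. We must undo $\phi$ by a small number of modifications in discs, keeping the overlay small. On the sphere, move one triangle back and use Alexander's trick.

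In positive genus, let $G$ be a small system of loops at a point $v$ which cuts the surface into a disc, and let $c$ be one of the loops. It is enough to keep track of $\phi(G)$. If $c$ and $\phi(c)$ cross, take an innermost bigon and push $\phi(c)$ just beyond $c$. Shrink the part of $\phi(G)$ inside the bigon into a tiny disc, and route the edges leaving it along the two sides of the bigon. The length of $\phi(c)$ and the number of points of $\phi(G)\cap c$ each grow by $O(|G|)$. The number of other crossings grows additively by a polynomial in these quantities. After a small number of such pushes, and a push across an annulus, $\phi$ fixes $c$ and the overlay is still small.

Now $\phi$ acts on $\pi_1$ as conjugation by a small power of $c$, which we undo by sliding $v$ around $c$. Then $\phi$ is isotopic to the identity relative to $v$. Removing innermost bigons between $G$ and $\phi(G)$, including those with a corner at $v$, reduces the overlay until $\phi$ fixes $G$. Alexander's trick finishes the proof.
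\end{proof}

The bigon argument applies to any essential curve in any small graph. So if $h$ takes a given simplicial annulus to another up to isotopy, we can find a small direct cylinder which does so exactly.

\subsection{Stacks}

Suppose $A$ contains a copy $E$ of a fixed triangulated annulus. Inserting a plug of weight $k$ along the core of $E\times I$, in a fixed pattern, gives a \emph{twist cylinder}. It represents the $k$th power of the twist about $E$. One layer of the plug can be split off into a twist cylinder of weight $\pm1$ by a fixed local modification. Hence a twist cylinder can be changed into a direct one at a cost polynomial in $n+|k|$.

A \emph{stack} is a concatenation of direct and twist cylinders. We shall repeatedly use the following consequence of Lemma \ref{lem:direct}. Suppose that two small stacks represent the same class, and that each consists of boundedly many direct cylinders and of twists about a common multicurve of small length. Then they form a relation, with one group for each component of the multicurve. Indeed, the class depends only on the total weight on each component. The totals in the two stacks differ by small amounts, because a multitwist of small norm about essential curves of small length has small exponents. The plugs on inessential curves form free groups.

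\begin{proposition}\label{pr:stack}
Let $A$ and $B$ be small.
\begin{enumerate}
\item Any two small stacks from $A$ to $B$ representing the same class are $\approx$.
\item If $\|h\|$ is exponential then $h$ is represented by a small stack. On the torus the weights may be taken exponential.
\item If moreover $h$ takes an essential curve $E$ in $A$ to a curve in $B$, up to isotopy, then there is such a stack in which $E$ has small length at every level and crosses no twisting curve.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $g\ge1$. Give Teichm\"uller space the Weil--Petersson metric. If $g=1$ we puncture the surface once, which does not change the mapping class group. We use the following facts \cite{Wol}. The metric is geodesically convex and CAT$(0)$, and length functions $\ell$ are convex. The gradient of $\sqrt\ell$ is bounded where $\ell\le1$. Any power of the twist about a curve of length $\ell$ moves a point by $O(\sqrt\ell)$. The distance is at most $O(\sqrt g)$ times the Teichm\"uller distance.

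Fix $\epsilon$ well below the Margulis constant. Given a hyperbolic surface $X$, replace each component of its $\epsilon$--thin part by an annulus, or for the cusp a disc, of bounded geometry and diameter. A triangulation \emph{fits} $X$ if it is uniformly bilipschitz to a metric obtained in this way. It then has $O(g)$ triangles.

A path in Teichm\"uller space lifts to a path of hyperbolic metrics whose derivative is the real part of a holomorphic quadratic differential, with $L^2$ norm proportional to the speed. On the thick part, the mean value inequality bounds this derivative pointwise, independently of $g$. So there is a constant $c>0$ with the following property. For any set of points of diameter at most $3c$, the cores of all their thin annuli form a multicurve, and triangulations fitting two of the points differ by a twist about this multicurve and a map of small norm.

Thus a segment of length at most $3c$, with fitting triangulations at its ends, has a stack. A triangle of such segments gives a relation of the kind described above. A path of small length, divided into segments, gives a small stack. By coning along geodesics, a loop of small length is filled by a small number of such triangles. Hence paths of small length with the same endpoints, and the same triangulations there, give $\approx$ stacks.

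Call $X$ an \emph{anchor} for $A$ if its systole is bounded below and lengths of closed curves in $A$ and in $X$ (with any cusp capped) agree up to a small factor. Anchors exist by untangling, and we may give a prescribed essential curve of $A$ any fixed short length. On an anchor, extremal length is comparable to squared length within a factor $O(g)$. By Kerckhoff's formula, anchors for $A$ and for $h^{-1}(B)$ are at Teichm\"uller distance $O(\log(n\|h\|))$. The Weil--Petersson geodesic between them gives the stack in (2). If $E$ is very short at both ends, convexity gives (3). On the torus, Euclid's algorithm gives a stack with exponential weights.

For (1) it remains to replace each layer of a stack by the stack of a path. For a direct cylinder use the Teichm\"uller geodesic between anchors. Lengths change by small factors along it, so the fitting triangulations can be chosen to differ from $A$ by maps of small norm, and Lemma \ref{lem:direct} applies. For a twist cylinder choose an anchor on which the curve is so short that every power of the twist moves it by less than $c$. Up to direct cylinders, the twist cylinder is then the stack of a single segment.
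\end{proof}

\subsection{Compression bodies}

Let $H$ be a compression body. Suppose its outer boundary $A$ has a small triangulation, and its inner boundary is a possibly empty union of tori with small triangulations. A \emph{flag} is a sequence of disjoint discs $E_1,\dots,E_m$ in $H$ such that
\begin{itemize}
\item the curves $\partial E_i$ have exponential length in $A$;
\item $\partial E_i$ is essential in the surface obtained by compressing $A$ along the earlier discs;
\item the last surface consists of spheres and a copy of the inner boundary.
\end{itemize}
Let $\xi$ be the sum of $2\,\mathrm{genus}-1$ over the aspherical components of a surface. An essential compression lowers $\xi$, so $m$ is small.

A \emph{tower} for a flag is built from the outside in. Start with a small stack leading to a triangulation in which $\partial E_1$ is the core of a simplicial annulus. Attach a coned $2$--handle, continue with stacks on the new surfaces, and so on. Finally cone off the spheres and join the tori to the inner boundary by stacks. All the stacks must represent maps of exponential norm. A tower on a solid torus, with exponential weights, is a \emph{standard solid torus}.

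Any small graph embedded with exponential length in $A$ is a subcomplex of a small triangulation differing from $A$ by a map of exponential norm. To see this, untangle in the complement of the graph, with an exponential parameter. So if $H$ has one tower then every flag has one, and all its stacks except the first and last can be taken trivial.

\begin{proposition}\label{pr:tower}
Any two towers on $H$ are $\approx$.
\end{proposition}

\begin{proof}
\emph{Step 1: parallel flags.} Suppose that $h$ is as in Proposition \ref{pr:stack}(3), and induces $\bar h$ on the surfaces compressed along $E$. Then a stack for $h$ followed by a $2$--handle is $\approx$ to a $2$--handle followed by a stack for $\bar h$. It is enough to check this one layer at a time. For a direct cylinder preserving the attaching annulus, both sides reduce to the same spine. A twist cylinder of any weight can first be made direct, so passing it through the handle is a relation.

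We also have $\|\bar h\|\le N\|h\|$ with $N$ small and independent of $h$. For a loop in the compressed surface can be pushed off the capping discs, and the uncompressed surface retracts to each compressed component by a map with small Lipschitz constant.

Call two flags \emph{parallel} if their first curves are isotopic, their second curves are isotopic under the induced identification of the compressed surfaces, and so on. Given towers for parallel flags, we push the discrepancy between them inwards through one handle after another. The logarithm of its norm grows additively, so the norm stays exponential. At the end it is trivial on the spheres. It is also trivial on the inner boundary, since a homeomorphism of $H$ which is the identity on $A$ is isotopic to the identity there. So the towers are $\approx$.

\emph{Step 2: disjoint flags.} Suppose two flags lie in one small family of disjoint discs. Use a triangulation in which the whole family is simplicial. By Lemma \ref{lem:spine}, both towers are $\approx$ to the decomposition along the whole family.

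\emph{Step 3: the general case.} Let $D$ be the union of the discs of the second flag. We may assume that it meets the $E_i$ in arcs, exponential in number. Give each $E_i$ a \emph{level} $j_i\ge0$, nondecreasing in $i$, so that $E_i$ meets $D$ in fewer than $2^{j_i}$ arcs. Initially all levels equal the same small number.

An outermost arc on $D$ lies on some $E_i$. Surgery gives two discs $E'$ and $E''$, disjoint from the flag, each with fewer arcs than $E_i$. One of them, say $E'$, has fewer than $2^{j_i-1}$ arcs. Let $A_j$ be the result of compressing $A$ along all discs of level at most $j$.

If $\partial E'$ is inessential in $A_{j_i-1}$, replace $E_i$ by $E''$. The disc bounded by $\partial E'$ contains no curve of level at least $j_i$, since these are essential. So the new flag is parallel to the old one.

Otherwise insert $E'$, with level $j_i-1$, after all discs of level less than $j_i$. Delete those later discs which have become inessential. Step 2 applies to this change. No $\xi(A_j)$ increases, and $\xi(A_{j_i-1})$ decreases, so this case occurs only a small number of times.

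The first case reduces the number of arcs, so after exponentially many steps the flag is disjoint from $D$. Each step increases the greatest length of a curve by at most the length of $\partial D$, so lengths remain exponential. Apply Step 1 once to each maximal run of steps of the first kind, and Step 2 to the other steps and at the end.
\end{proof}

\section{Standardising balls and solid tori}\label{sec:balls}

In this section $M$ is a small weighted triangulation, with exponential weights, of $S^3$ or of a closed hyperbolic manifold. In particular it is irreducible and contains no projective plane.

\subsection{Skeleta}

A \emph{box} is a subcomplex bounded by a copy of a fixed triangulated torus, on which we fix a theta graph with disc complement. We consider disjoint boxes containing all the plugs. Each is a standard solid torus, except for at most one \emph{black} box. Let $Y$ be their exterior.

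A \emph{skeleton} is a polyhedron $P\subset Y$ which meets each boundary torus transversely in its theta graph, whose interior links embed in the complete graph $K_4$, and such that $P\cup\partial Y$ cuts $Y$ into balls. A \emph{vertex} is a point with link $K_4$. The \emph{complexity} is the number of vertices plus a large constant times the number of boxes. By Lemma \ref{lem:spine}, a small skeleton together with its boxes determines a $\approx$--class. Every $M$ arises in this way: put a box around each plug and dualise the rest.

We \emph{tidy} a small skeleton by repeating the following operations; compare \cite[\S2.2]{Mat}.
\begin{enumerate}
\item Replace a standard solid torus whose meridian is shorter than a fixed constant by a skeleton with boundedly many vertices.
\item Puncture or collapse $P$, away from the boxes.
\item If $P$ has a one-dimensional part, or a face which is not a disc, there is a sphere meeting $P$ in a point or in an essential circle of that face. Split $M$ along it.
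\item If a face adjacent to a box $B$ has a free edge, there is a disc meeting $P$ in one arc, with boundary a loop dual to an edge of the theta graph of $B$. Split off a neighbourhood of the union of $B$ and this disc. This summand is $B\cup V$, where $V$ is a standard solid torus.
\end{enumerate}
By Lemma \ref{lem:spine} and Remark \ref{rem:sum} these operations preserve the class of the connected sum. They do not increase the total complexity, and the process stops after a small number of steps. A resulting skeleton with neither vertices nor boxes is a point. Any other is \emph{tidy}: it is dual to a one-vertex gluing of tetrahedra and \emph{chambers}, a chamber being a box with a collar, bounded by two triangles.

\begin{definition}
A connected surface is \emph{useful} for a tidy skeleton if the following hold. It meets the tetrahedra in normal discs and at most one octagon. It meets each chamber in vertex-linking discs and, if the box is not black, meridian discs. It is either a sphere other than the vertex link, or a disc which in addition crosses the collar of one chamber in a vertical annulus and ends on an essential curve of the box.
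\end{definition}

\begin{lemma}\label{lem:cut}
Let $S$ be useful and of exponential weight. If $S$ is a sphere then $M\approx M_1\#M_2$. If $S$ is a disc ending on $B$, then $M\approx M_1\#(B\cup V)$, where $V$ is a standard solid torus with meridian $\partial S$. The $M_i$ have small skeleta of smaller total complexity, whose boxes are among those of $M$.
\end{lemma}

\begin{proof}
\emph{Step 1: a spanning tree with few runs.} Let $G$ be the intersection of $S$ with the triangles of the gluing. It is a connected graph. Its edges lie in a small number of families of parallel normal arcs. Order the edges family by family, and by position within each family. Let $\Phi$ be the greedy spanning tree: it contains an edge unless its endpoints are joined by earlier edges. A \emph{run} is a maximal set of consecutive arcs of one family lying in $\Phi$. We claim that the number of runs is small.

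The rectangles between consecutive arcs are the edges of a graph, whose vertices are the segments of edges between consecutive points of $S$. Let $R$ be a component of this graph. The $I$--bundle over $R$ is trivial, since a M\"obius band with boundary on $S$ would give a projective plane. Its two sides are embedded subgraphs $R_0,R_1$ of $G$, and the isomorphism $R_0\cong R_1$ preserves the order of the edges. So it matches their greedy spanning trees.

The forest $\Phi\cap R_i$ lies in the greedy tree of $R_i$. If it is not all of that tree, each of its components meets an edge of $G$ outside $R_i$. Next to such an edge, on the side of $R$, lies a piece of a triangle which is not a rectangle, and each triangle has at most four such pieces. So the total number of edges of these greedy trees missing from $\Phi$ is small. Hence only a small number of rectangles have exactly one side in $\Phi$, which proves the claim.

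\emph{Step 2: a Heegaard splitting.} Each run spans a rectangle in its triangle. Let $H^+$ be a regular neighbourhood of the edges of the gluing and of these rectangles. It is a handlebody of small genus, being a neighbourhood of the edges together with one chord for each run. Its complement $H^-$ in $Y$ is a compression body. If $S$ meets a box in meridian discs, we include that box in $H^-$.

The arrangement of the rectangles gives $\Sigma=\partial H^+$ a small triangulation. Adding chords merely subdivides the cell structure. So by Lemma \ref{lem:spine}, $M$ is $\approx$ to the union of the remaining boxes with towers on $H^+$ and $H^-$. By Proposition \ref{pr:tower} we may now use any other disc systems of exponential length.

\emph{Step 3: new discs.} The surface $S\cap H^+$ is a disc, a neighbourhood of $\Phi$. So $S\cap H^-$ is a disc or a spanning annulus. Let $Q$ be the polyhedron dual to the pieces into which $S$ cuts the gluing. It has a point in each piece which is a ball, an arc across each piece of a triangle, and a disc across each segment of an edge. It continues across the collars to the remaining boxes. Let $\Gamma\subset Q$ consist of the graphs on the boxes and of the dual $1$--skeleton, omitting the arcs which cross the rectangles of Step 2. Then $H^-$, cut along $S$, is a neighbourhood of $\Gamma$ and of the boundaries of the boxes.

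Since $\Phi$ is a tree, $Q\cap H^+$ is a union of discs. Together with $S\cap H^+$ they cut $H^+$ into three balls, one at the vertex and one on each side of $S$. Their number is therefore small. The singular set of $Q$ lies in $\Gamma$, and is small because it comes only from the pieces which are not products. The first Betti number of $\Gamma$ is small too. Prune the leaves of $\Gamma$ lying inside faces of $Q$, and suppress the bivalent vertices there. The result is a small graph. In $H^-$ take the discs dual to its edges off the boxes, and $S\cap H^-$ if that is a disc.

All these discs have exponential length on $\Sigma$. The union of their boundaries is a small graph, since at most three sheets of $Q$ meet along an edge. Make it simplicial by a change of triangulation of exponential norm. The two stacks adjacent to $\Sigma$ cancel, and we are left with a small handle decomposition containing $S$. Cut along $S$, it carries $Q$.

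The theta graphs of the boxes which miss $S$ lie in $Q$, so these boxes are attached by maps of small norm. If $S$ ends on $B$, then the stack attaching $B$, together with a neighbourhood of $S$, is a punctured standard solid torus. Now apply Remark \ref{rem:sum} and Lemma \ref{lem:spine}. The components of $Q$ are the required skeleta. In the disc case the graph of $Q$ on $B$ becomes free boundary.

\emph{Step 4: complexity.} A tetrahedron containing only triangles gives one vertex of $Q$. In a tetrahedron containing a quadrilateral or an octagon, every piece has a circle or a theta graph as link. The same holds for the pieces of a chamber cut by meridian discs, since its meridian is not parallel to an edge. A useful surface has a quadrilateral or an octagon, or else destroys a box. So the complexity drops.
\end{proof}

\begin{lemma}\label{lem:useful}
Suppose that $M=S^3$ and there is no black box, or that the boundary of the black box compresses in its exterior. Then a tidy skeleton has a useful surface of exponential weight.
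\end{lemma}

\begin{proof}
First we find some useful surface. Triangulate each solid torus chamber with one vertex and as few tetrahedra as possible. Such a triangulation contains no connected planar surface, normal or with one octagon, whose boundary curves are all trivial, other than the vertex-linking disc. For otherwise we could cap it off, cut along the resulting sphere as in Step 4 above, and tidy, obtaining a smaller triangulation. Operation (4) would not occur, as the meridian is long.

We now have an ordinary one-vertex triangulation. In the first case it contains a normal sphere other than the vertex link, or a sphere with one octagon \cite{Tho,JR}. In the second case the usual normalisation gives a normal compressing disc. Call the surface $S$. Call a curve of $S$ on the boundary of a chamber \emph{bad} if it is $\partial S$, or is neither trivial nor meridional.

If there are bad curves, take one bounding a subdisc of $S$ with no bad curve inside. The adjacent piece of this subdisc lies outside the chambers, since otherwise the bad curve would be null-homologous in a solid torus. Capping its other boundary curves gives a useful disc. If there are no bad curves, cap all the pieces of $S$ outside the chambers. By our choice of triangulations, the resulting spheres are not all vertex links, so one is useful.

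Now fix the quadrilateral and octagon types of this useful surface. If it is a disc, also fix a normal arc type absent from its boundary curve. Introduce a variable for each kind of disc, including the meridian and vertex-linking discs in the chambers, and for the two remaining arc types of the boundary. The matching equations form a small linear system with exponential coefficients. Its fundamental solutions are therefore exponential, and they are connected surfaces. Euler characteristic is linear, so some fundamental summand of our surface has $\chi>0$. It has at most one octagon. It is not the vertex link, because a vertex-linking summand is always a component. So it is useful.
\end{proof}

\begin{theorem}\label{th:ball}\
\begin{enumerate}
\item If $M$ is homeomorphic to $S^3$, then $M\approx\partial\Delta^4$.
\item Suppose $M=Z\cup B$ along a simplicial torus which misses the plugs and compresses in $Z$. Then $M\approx N\#(B\cup V)$. Here $V$ is a standard solid torus, $N$ has exponential weights, and both depend only on $Z$.
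\end{enumerate}
\end{theorem}

\begin{proof}
In case (2), make $B$ a black box. Tidy, apply Lemmas \ref{lem:useful} and \ref{lem:cut}, and repeat. In case (1) continue on every summand. In case (2) continue on the summand containing $B$, until a disc ending on $B$ is used. The total complexity decreases and the boxes never change. So the number of steps is small, and the same bounds apply at every step.

A summand which is the union of two standard solid tori is a $3$--sphere, so the two meridians meet once. Proposition \ref{pr:tower} changes it into a fixed triangulation.
\end{proof}

\begin{corollary}\label{co:common}
Two small triangulations containing homeomorphic spines as subcomplexes are $\approx$. In particular, a small subdivision outside the plugs does not change the $\approx$--class.
\end{corollary}

\begin{proof}
By Theorem \ref{th:ball}(1) and Remark \ref{rem:sum}, each complementary ball may be replaced by a cone. Apply Lemma \ref{lem:spine}.
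\end{proof}

\subsection{Cores}

From now on $M$ is hyperbolic. Gromov's vanishing theorem \cite{Gro} says that a closed hyperbolic $m$--manifold has no open cover of multiplicity at most $m$ by sets with amenable image in $\pi_1$.

A sphere in $M$ bounds a ball. A torus compresses, so it bounds either a solid torus, or a knot exterior which becomes a ball when a neighbourhood of a compressing disc is added. Call this the \emph{light} side. It has cyclic image in $\pi_1M$. By the vanishing theorem the other side does not, and the light sides of disjoint surfaces are nested or disjoint.

\begin{definition}
A \emph{core} is the closure $K$ of the complement of finitely many disjoint light sides. The \emph{slope} of a torus in $\partial K$ is the curve which is null-homologous in its light side. If $K$ has a small triangulation in which the slopes have exponential length, its \emph{completion} $\widehat K$ is obtained by attaching coned balls, and standard solid tori with these slopes as meridians.
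\end{definition}

Replacing a knot exterior in this way replaces one ball by another, so $\widehat K$ is homeomorphic to $M$. There is a homotopy equivalence $M\to\widehat K$ which is the identity over $K$. Any disjoint union of spheres and tori has exactly one complementary component which is a core, and this component contains every core disjoint from the surfaces.

\begin{proposition}\label{pr:core}
If $K\subset K'$ are cores with completions, and $K$ is a subcomplex of a small subdivision of $K'$, then $\widehat K\approx\widehat{K'}$.
\end{proposition}

\begin{proof}
The submanifold $K$ is a core of $\widehat{K'}$, with the same slopes. We replace its light sides $X$ one at a time. Let $Z$ be the exterior of $X$. For a ball use Theorem \ref{th:ball}(1). For a solid torus use Theorem \ref{th:ball}(2) with $Z$ as the black box; the summand $N$ is a $3$--sphere.

For a knot exterior, let $V_X$ be its replacement. The boundary of $Z$ compresses, so
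\[Z\cup X\approx N\#(X\cup V),\qquad Z\cup V_X\approx N\#(V_X\cup V).\]
Both $X\cup V$ and $V_X\cup V$ are $3$--spheres, and Theorem \ref{th:ball}(1) applies.
\end{proof}

\section{Following the Ricci flow}\label{sec:flow}

\subsection{The class of a metric}

For a metric $g$ on $M$, let $\rho(x)$ be the largest $r\le1$ such that the sectional curvature is at least $-r^{-2}$ on $B(x,r)$. Put
\[w(x)=\rho(x)^{-3}\vol B(x,\rho(x)),\qquad M_w=\{x: w(x)\ge w\}.\]
The function $\rho$ is $1$--Lipschitz. By Bishop--Gromov, $w(x)$ changes by a bounded factor over a bounded distance in the metric $\rho^{-2}g$.

A region has \emph{bounded geometry} if, on a neighbourhood of definite size, the curvature is bounded and the injectivity radius is bounded below. It is then covered by a \emph{uniform} triangulation, whose simplices are uniformly bilipschitz and uniformly $C^2$. Two uniform triangulations have, after a slight isotopy, a common subdivision with boundedly many simplices in each simplex. This is Whitehead's local construction \cite[\S10]{Mun}, carried out in boundedly many families of disjoint charts.

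A core is \emph{tame} if it lies in a region of bounded geometry, is a subcomplex of a small subdivision of a uniform triangulation, and has boundary collars which are products up to a small bilipschitz constant. By Corollary \ref{co:common}, the class of its completion does not depend on the uniform triangulation.

\begin{lemma}\label{lem:tori}
There are constants $w_0,c_0>0$ with the following property. Suppose that $w\le w_0$, that $\vol(g)$ is small and that $M_{c_0w}$ has bounded geometry. Then there is a tame core in $M_{c_0w}$ which contains every core lying in $M_w$.
\end{lemma}

\begin{proof}
\emph{Step 1: a separating surface.} Smooth $\rho$, and smooth the distance $d$ from $M_w$ in the metric $\rho^{-2}g$. On the band $1<d<1+\pi$ put $h=a\rho^{-1}\cot(d-1)$, where $a$ is a large constant. Choose $c_0$ so that $\{d\le6\}\subset M_{c_0w}$. Let $\Omega_0$ be a sublevel set of $d$ with boundary near the middle of the band. Minimise
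\[\area(\partial\Omega)-\int(\chi_\Omega-\chi_{\Omega_0})h\]
over sets differing from $\Omega_0$ inside the band. This is Gromov's $\mu$--bubble problem; see \cite[\S3]{CL}. There is a smooth minimiser. Comparison with $\Omega_0$, chosen by the coarea formula, shows that its area is small. Each component $F$ of $\partial\Omega$ satisfies
\begin{equation}\label{eq:stab}
\int_F|\nabla\phi|^2+K_F\phi^2\ \ge\ \tfrac12\int_F(R+h^2-2|\nabla h|)\phi^2\ \ge\ \int_F\bigl(\tfrac14h^2-Ca\rho^{-2}\bigr)\phi^2 .
\end{equation}

\emph{Step 2: $F$ is a sphere or a torus.} Suppose $|h(x)|\ge a/\rho(x)$ at some $x\in F$. Then the last coefficient in \eqref{eq:stab} is at least $h(x)^2/100$ within distance $ca/|h(x)|$ of $x$. The Schoen--Yau radius estimate (see \cite{CL}) says that a ball on which $-\Delta+K_F\ge\kappa>0$, and which is not all of $F$, has radius $O(\kappa^{-1/2})$. For $a$ large, $F$ therefore lies in this region, and taking $\phi=1$ shows that it is a sphere.

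Otherwise fix $x\in F$ and put $r=c\rho(x)$, for a small constant $c$. Comparison with $\Omega$ minus a ball gives $\area(F\cap B(x,r))\le Cw\rho(x)^2$. Suppose $F$ has genus at least two, and let $B_t$ be the intrinsic ball about $x$, with boundary length $L(t)$.

If $B_{r/2}$ had noncyclic image in $\pi_1F$, then $\chi(B_t)\le-1$ for $t\ge r/2$. Let $\phi$ be a smooth radial function falling from $1$ to $0$ on $[r/2,r]$. The Fiala--Hartman inequality $L'(t)\le2\pi\chi(B_t)-\int_{B_t}K_F$ gives
\[\int_FK_F\phi^2\le-2\pi-\int(\phi^2)''L\,dt\le-2\pi+Cw.\]
This contradicts \eqref{eq:stab} if $w_0$ is small enough.

So, in the metric $\rho^{-2}g$, all balls in $F$ of a fixed radius have cyclic image and area $O(w)$. By Guth's theorem \cite{Gut}, $F$ maps to a graph with fibres much smaller than that radius. This gives a cover of multiplicity two which contradicts the vanishing theorem.

\emph{Step 3: the core.} By averaging over perturbations, a fine uniform triangulation has edges meeting $\partial\Omega$ in a small number of points. Normalise $\partial\Omega$ by isotopies and compressions. We obtain spheres and tori of small weight, which separate $M_w$ from $\{d\ge6\}$. Let $K$ be the complementary core. It remains to show that $K$ meets $M_w$; the same argument shows that $M_w$ is not empty.

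Suppose not. Cover $K$ by balls $B(x_i,\epsilon\rho(x_i))$ whose doubles have bounded multiplicity. For a small constant $\epsilon$ the doubles have virtually nilpotent image in $\pi_1M$, by the generalised Margulis lemma \cite{KW}. Take bump functions $\phi_i$ equal to $1$ on the balls and supported in the doubles. For each light side of $K$ add the restriction to it of $(1-\sum\phi_i)_+$.

These functions give a map to a nerve of bounded dimension, uniformly Lipschitz for $\rho^{-2}g$. In that metric the preimage of each open simplex of positive dimension has volume $O(w)$. For $w_0$ small, successive radial projections push the map into the $2$--skeleton, as in \cite[\S3.4]{Gro} and \cite{B3MP}. The preimages of the open stars again contradict the vanishing theorem.
\end{proof}

To bound slopes, fix an integral basis of $H^2(M;\mathbb R)$. The \emph{helicity} of an exact $2$--form $\omega=d\alpha$ is $\mathcal H(\omega)=\int\alpha\wedge\omega$. Let $\Lambda(g)\ge1$ be the least number such that, with $L^2$ norms,
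\[|[\omega]|\le\Lambda\|\omega\|\ \text{ for closed }\omega,\qquad|\mathcal H(\omega)|\le\Lambda\|\omega\|^2\ \text{ for exact }\omega.\]

\begin{lemma}\label{lem:slope}
If $M$ has a small triangulation, the slopes of a tame core have length at most $e^N\Lambda(g)$, where $N$ is small and independent of $\Lambda(g)$.
\end{lemma}

\begin{proof}
A boundary torus $F$ has a basis of curves of small length. These curves, and their translates in the collar, have dual $2$--forms of small norm supported in thin tubes. If $H_1(F)\to H_1(M;\mathbb R)$ is nonzero, the slope generates its kernel, and the first inequality bounds its integer matrix.

Otherwise consider $\lk(x^-,y)$ on $H_1(F)$, where $x^-$ is pushed into the light side. This form is nonzero, since its antisymmetrisation is the intersection form. So the slope generates its left kernel. The entries are bounded by polarising the second inequality. Their denominators divide the order of the torsion of $H_1(M)$, which is exponential.
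\end{proof}

Call $g$ \emph{controlled} if its volume is small, $\Lambda(g)$ is exponential, and $M_w$ has bounded geometry for each of the finitely many constants $w$ that we use. Two tame cores lie in a common $M_w$, and hence in a third tame core. By Proposition \ref{pr:core}, their completions define a single $\approx$--class, which we denote by $[g]$.

\subsection{The flow}

Let $g(t)$ be a Ricci flow with surgery on $M$, with $R\ge-6$ at $t=0$. Since $M$ is irreducible, surgery only splits off $3$--spheres, which we discard. Put $s=\frac14\log(1+4t)$ and $g_s=g(t)/(1+4t)$. Then $\partial_sg_s=-2E$, where $E=\Ric+2g_s$. We use the following results of Perelman \cite[\S\S4--8]{Per}; see also \cite{KL}, and \cite{AST} for (P4).

\begin{enumerate}
\item[(P1)] We have $R(g_s)\ge-6$ and $\vol(g_s)+\int_0^s\!\int(R+6)\le\vol(g_0)$.
\item[(P2)] Given $w,s_0>0$, there is $r>0$ such that, for $s\ge s_0$, each point of $M_w$ has a backward parabolic neighbourhood of radius $r$ untouched by surgery. On it, curvature and its derivatives are bounded in terms of $w$ and $s_0$.
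\item[(P3)] Given $w$ and $A$, there is $w'$ such that, for $s\ge1$, every point with $R\le0$ within distance $A$ of $M_w$ lies in $M_{w'}$.
\item[(P4)] Any closed $3$--manifold with $R\ge-6$ has volume at least $v_3$ times its simplicial volume, where $v_3$ is the volume of the regular ideal tetrahedron.
\end{enumerate}

Statement (P2) is \cite[6.8, 7.3]{Per}, and (P3) follows from it and \cite[6.3]{Per}. They require the surgery to be sufficiently precise. Perelman states them for normalised initial data and large times. Any smooth metric becomes normalised on scaling it up, so their constants do not depend on $g_0$ or on $M$.

\begin{lemma}\label{lem:helicity}
If the surgery is sufficiently precise, then $\Lambda(g_s)\le Ce^{Cs}\Lambda(g_0)$.
\end{lemma}

\begin{proof}
We use the unnormalised flow. Given a closed $2$--form at time $t_1$, solve $\partial_t\omega=dd^*\omega$ backwards in time. This preserves the cohomology class. The Bochner formula gives
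\[\frac d{dt}\|\omega\|^2=\int2|\nabla\omega|^2+R|\omega|^2,\]
and for exact forms
\[\frac d{dt}\mathcal H(\omega)=2\int d^*\omega\wedge\omega.\]
Since $R\ge-6/(1+4t)$, the energy $(1+4t)^{3/2}\|\omega\|^2$ decreases as $t$ decreases. Without surgery, it follows that $\|\omega(t)\|^2$ and $\iint|\nabla\omega|^2$ are at most $(1+4t_1)^{3/2}\|\omega(t_1)\|^2$. The change in helicity is then at most $C(1+t_1)^2\|\omega(t_1)\|^2$, and the lemma follows.

A surgery takes place on a strong neck of some radius $h$: a long region which is close to a shrinking round cylinder during the preceding time $h^2$. We must transfer $\omega$ to the manifold before surgery. Divide an unmodified part of the neck next to the cap into $m$ segments of length $h$, numbered towards the cap. Let $a_i$ be the integral of $|\omega|^2$ over the $i$th segment, and let $a_j$ be the least of these.

On the ball formed by the $j$th segment and everything beyond it, write $\omega=d\beta$. We can arrange that $\|\beta\|\le Ch\|\omega\|$ on that segment, and $\|\beta\|\le C\|\omega\|$ on the ball. Replace $\omega$ there by $d(\chi\beta)$, where $\chi$ falls from $1$ to $0$ across the segment. The new form extends by zero to the manifold before surgery, and we resume the equation from a time arbitrarily close to the surgery time.

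The squared norm loses the integral $b$ beyond the $j$th segment, and gains at most
\[Ca_j\le\frac{C}{m-1}\Bigl(b+\sum_{i<j}a_i\Bigr).\]
The helicity changes by at most $C(a_j+b)$. On the strong neck $R$ is comparable to $h^{-2}$. So the energy identity, with cutoffs in space and time, gives
\[\sum_{i<j}a_i\le C\iint|\nabla\omega|^2+R|\omega|^2,\]
where the integral is over the past of these segments and their neighbours in the strong neck, and $C$ is independent of $m$.

These regions have bounded overlap for different surgeries. Indeed, if two of them at different surgery times met, the earlier cut would lie in the later strong neck. Fix $m$ large. Then the gains use up at most half of the dissipation and half of the losses $b$. The previous estimates therefore hold with a larger constant. They also bound the sum of all the quantities $a_j+b$, and hence the total jump in helicity.
\end{proof}

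\begin{proposition}\label{pr:follow}
Suppose $g_0$ is controlled, with bounded curvature and $R\ge-6$. If $s\ge1$ is small, then $g_s$ is controlled and $[g_s]=[g_0]$.
\end{proposition}

\begin{proof}
The flow is smooth, with bounded curvature, up to a definite time $s_0$. A tame core for $g_0$ is tame for $g_{s_0}$. From then on the metrics are controlled, by (P1), (P2) and Lemma \ref{lem:helicity}.

By (P2) there is a constant $\tau>0$ such that the core given by Lemma \ref{lem:tori} at time $s$, with $w=w_0$, survives and is tame back to time $s-\tau$. Surgeries in its complement only remove balls and replace them by balls, so its slopes are unchanged. Hence $[g_s]=[g_{s-\tau}]$, and a small number of such steps suffices.
\end{proof}

\section{Restarting the flow}\label{sec:restart}

We fix a large constant $L$, and then a much larger constant $D$.

\begin{lemma}\label{lem:quiet}
Let $g_0$ be as in Proposition \ref{pr:follow}, and let $1/\delta$ be small. There are a small $s\ge2$ and a tame core $K$ for $g_s$, bounded by tori, with the following properties.
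\begin{enumerate}
\item Near $K$ we have $|E|_{C^{10}}\le\delta$, and $K$ lies within bounded distance of the Margulis thick part.
\item The boundary tori have disjoint collars $F\times[-D,2]$ of bounded geometry, with $F\times[0,2]\subset K$. On each, $g_s$ is within $\delta$ in $C^{10}$ of a hyperbolic metric
\begin{equation}\label{eq:collar}
dx^2+\gamma\,(\cosh x+S\sinh x)^2,
\end{equation}
where $\gamma$ is flat, $S$ is parallel and symmetric, $\det S=1$ and $|S-I|\le e^{-3D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta_1$ be an inverse polynomial, to be chosen. By (P1) there is a small $s\ge2$ with $\int_{s-1}^s\int(R+6)\le\delta_1$. We have
\[(\partial_s-\Delta)(R+6)=2|E|^2-4(R+6).\]
Integrate against a cutoff in a neighbourhood given by (P2), and interpolate with the derivative bounds. For any fixed $w$, this bounds any fixed number of derivatives of $E$ near $M_w$ by $\delta_2=C\delta_1^c$. By (P3) and connectedness, the same holds within any fixed distance of $M_w$. So large balls about these points are close to balls in complete hyperbolic manifolds.

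Fix $\mu$ far below the Margulis constant, and below the injectivity radius on $M_{c_0w_0}$. Let $K_1$ be the component of $\{\inj\ge\mu\}$ containing the core of Lemma \ref{lem:tori}. By connectedness, the preceding paragraph applies within distance $10D$ of every point of $K_1$. Each point of $\partial K_1$ is thus modelled on a point in a Margulis tube or cusp. If the axis is within distance $2D$, the whole tube lies in the almost hyperbolic region, and we add it to $K_1$.

At any other boundary point, the local cover is within $O(\delta_2)$ of hyperbolic, and the short loops act by almost commuting almost isometries. These stay a definite distance from the identity. So, up to errors $O(\delta_2)$, the injectivity radius is a function of the distance to an axis or a horosphere, with derivative bounded below. Its smoothed level set $F$ has Gauss curvature $O(\delta_2)$, and its shape operator $S$ satisfies $|\nabla S|=O(\delta_2)$ and $\det S=1+O(\delta_2)$.

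The area and diameter of $F$ are small, because the volume of $M$ is small. So these errors accumulate only by a small factor. For suitable $\delta_1$, then, $F$ is a torus, and its metric and shape operator are as close as required to a flat metric and a parallel tensor. The normal exponential map gives the collar. The region $K$ bounded by these tori contains a core, and so is a core.
\end{proof}

Fix a smooth nondecreasing function $\beta$ with $\beta(x)=x$ for $x\le-5$ and $\beta(x)\le\min(x,-4)$ everywhere. Define
\[\Psi(g)=\int\bigl(|\beta(R)|/6\bigr)^{3/2}.\]
If $R\ge-6$ then $\Psi(g)\le\vol(g)$. Conversely, for any closed $g$, constant barriers give a positive solution of $-8\Delta u+\beta(R)u=-6u^5$. Multiplying by $u$ and using H\"older's inequality, we get
\begin{equation}\label{eq:conf}
R(u^4g)\ge-6,\qquad\vol(u^4g)\le\Psi(g).
\end{equation}
If the curvature of $g$ and its first derivatives are bounded, then so are $u$, $1/u$ and the curvature of $u^4g$.

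A \emph{tube} is a round neighbourhood of the closed geodesic in a quotient of $\mathbb H^3$ by a loxodromic.

\begin{lemma}\label{lem:tube}
Let $X$ be a solid torus or a knot exterior. Let $g$ be a metric on $X$ which agrees near the boundary with a tube $V$, so that the slope of $X$ is the meridian of $V$. Then $\Psi(g)\ge\vol(V)$.
\end{lemma}

\begin{proof}
Take the $k$--fold cyclic covers $X_k$ and $V_k$. There is a degree one map $X_k\to V_k$ which is the identity on the boundary. Fix a closed geodesic in any closed hyperbolic manifold. Cyclic subgroups are separable \cite{Ham}, so each power of this geodesic has an embedded tube of any given radius in some finite cover $N$.

Choose the power whose length is nearest to that of the core of $V_k$. The differences in length and in twist are bounded. Spreading them along the core identifies this tube with $V_k$ by a map which tends smoothly to an isometry as $k\to\infty$. Replace the tube by $X_k$. The resulting manifold maps to $N$ with degree one, so its simplicial volume is at least that of $N$. By \eqref{eq:conf} and (P4),
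\[\vol(N)-k\vol(V)+k\Psi(g)+o(k)\ge\vol(N).\qedhere\]
\end{proof}

\begin{proposition}\label{pr:restart}
There is a constant $\epsilon>0$ with the following property. Let $g_0$ be controlled, with bounded curvature and $R\ge-6$. Then one of the following holds.
\begin{enumerate}
\item The hyperbolic metric $g_{\mathrm{hyp}}$ is controlled, and $[g_0]=[g_{\mathrm{hyp}}]$.
\item There is a controlled metric $g_0'$ with $R\ge-6$ and a universal curvature bound, such that $[g_0']=[g_0]$ and $\vol(g_0')\le\vol(g_0)-\epsilon$. Moreover
\[\log\Lambda(g_0')\le\log\Lambda(g_0)+C\log\log(3\Lambda(g_0))+N,\]
where $N$ is a polynomial in $n$ and $\vol(g_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ and $K$ from Lemma \ref{lem:quiet}. Perturb $g_s$ to a metric $g$ which is exactly \eqref{eq:collar} on the collars, away from their ends. For suitable $\delta$ we have $\Psi(g)\le\vol(g_0)+\epsilon$. We now replace each light side $X$ of $K$ by a solid torus with the same slope. Let $\ell$ be the length of the slope on $F=F\times\{0\}$. The area of $F$ is bounded below.

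\emph{Case 1: $\ell\le L$.} The collar is very close to a cusp. Go in, by at most $\log L+1$, to a torus $F'$ on which the slope has length at most $1$ and bounded below. The part of $X$ beyond $F'$ contributes at least $0.4\area(F')$ to $\Psi$, since the corresponding cusp has volume $\frac12\area(F')$.

Make the metric exactly a cusp near $F'$, at negligible cost if $D$ is large. Attach a flat solid torus along $F'$. Its volume is at most $\area(F')/4\pi$. Its boundary has mean curvature at least $2\pi$, while $F'$ has mean curvature $2$ in the cusp. Mollifying in $x$ therefore keeps $R$ bounded below, uniformly as the width of the mollification tends to zero. For a fixed narrow width, $\Psi$ drops by a definite amount.

\emph{Case 2: $\ell>L$.} There is a tube whose boundary is $(F,\gamma)$, with the given meridian. Extend it outwards by distance $2$. Its metric $g^*$ has the form \eqref{eq:collar} with a tensor $S^*$. Both $S$ and $S^*$ are within $\theta$ of $I$, where $\theta\to0$ as $L\to\infty$. Put $\eta=|S^*-S|$. Both determinants are $1$, so $S^*-S$ is within $O(\theta\eta)$ of a traceless tensor $\sigma$. On $|x|\le2$ we then have
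\[h:=g^*-g=\psi(x)\,e^{2x}\gamma\sigma+O(\theta\eta),\qquad\psi(x)=1-e^{-2x}.\]

Choose a smooth $f_+$, equal to $0$ for $x\le-1$ and to $\psi$ for $x\ge1$, with $0\le f_+'\le\psi'$. Put $f_-=\psi-f_+$. We can write $h=h_++h_-$ with $h_\pm=f_\pm e^{2x}\gamma\sigma+O(\theta\eta)$, where $h_+=0$ for $x\le-1$ and $h_-=0$ for $x\ge1$. So $g+h_-$ joins $K$ to the inside of the tube, and $g+h_+$ joins $X$ to the outside of the tube.

On the collar, the quantity
\[\Psi(g+h_+)+\Psi(g+h_-)-\Psi(g)-\Psi(g^*)\]
equals $-D^2\Psi(h_+,h_-)+O(\eta^3)\area(F)$. The mixed term is supported in $|x|\le1$. Hyperbolic metrics are critical for compactly supported variations of $\Psi$, so we may compute it in any coordinates on the space of metrics. Up to $O(\theta\eta^2)\area(F)$, we may also compute it at the cusp.

The metric $dx^2+e^{2x}\gamma e^{f\sigma}$ has the volume form of the cusp and $R=-6-\frac14(f')^2|\sigma|^2$. Its quadratic contribution to $\Psi$ is $\frac1{16}\int(f')^2|\sigma|^2$. So the quantity above is
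\[-\tfrac18|\sigma|^2\int f_+'f_-'\,d\!\vol+O(\theta\eta^2)\area(F)\le-c\,\eta^2\area(F).\]
Lemma \ref{lem:tube}, applied to $g+h_+$ on $X$ together with the collar, bounds its value of $\Psi$ below by that of the extended tube. Combining the two inequalities, replacing $X$ by the tube, joined by $g+h_-$, lowers $\Psi$ by at least $c\eta^2\area(F)$.

\emph{The new metric.} Let $g'$ be the resulting metric on $\widehat K\cong M$. Its curvature and the first derivatives of its curvature have universal bounds. We next bound $\Lambda(g')$.

On each new solid torus, including its collar, a closed $2$--form $\omega$ has a primitive $\alpha$ with $\|\alpha\|/\|\omega\|$ bounded by a polynomial in the radius and the volume. For a flat solid torus this follows from the Bochner formula, as the boundary is convex. The same then holds for a tube of radius $1$, which is uniformly bilipschitz to a flat one. In a larger tube we extend $\alpha$ by integrating radially. The tori of radius at least $1$ are uniformly quasiconformal to one another, and the $L^2$ norm of a $1$--form on a surface is conformally invariant. So the extension costs only a polynomial in the radius.

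Subtract $d(\chi\alpha)$ from $\omega$, where $\chi$ cuts off in $F\times[1,2]$. We get a cohomologous form supported in $K$. It is also a form for $g$, with the same class and helicity, since it pulls back under the map $M\to\widehat K$. The subtraction changes the helicity by at most $C(\|\alpha\|+\|\omega\|)^2$. The tube radii are $O(\log\ell)$, and Lemmas \ref{lem:slope} and \ref{lem:helicity} now give the bound stated in (2), for $g'$. So $g'$ is controlled. It shares the tame core $K$ with $g_s$, and hence $[g']=[g_s]=[g_0]$.

If $\Psi(g')\le\vol(g_0)-\epsilon$, the conformal change \eqref{eq:conf} gives conclusion (2).

Otherwise, for $\epsilon$ small enough, Case 1 did not occur, and $\sum_F\eta^2\area(F)\le C\epsilon$. So $E(g')$ is $O(\sqrt\epsilon)$ in both $C^2$ and $L^2$. It vanishes outside a bounded neighbourhood of the Margulis thick part. The stability theorem of Hamenst\"adt and J\"ackel \cite[Theorem 2]{HJ}, which extends a theorem of Tian, applies to such metrics, with no bound on the volume or the injectivity radius. It gives a hyperbolic metric whose $C^2$ distance from $g'$ tends to zero with $\epsilon$. This metric is controlled, and $K$ is a tame core for it. This is conclusion (1).
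\end{proof}

\section{Main theorems}\label{sec:main}

\begin{theorem}\label{th:main}
There are constants $C$ and $d$ such that any two triangulations of a closed orientable hyperbolic $3$--manifold, each with at most $n$ tetrahedra, are related by at most $Cn^d$ Pachner moves.
\end{theorem}

\begin{proof}
Let $T$ be one of the triangulations. It gives a small Heegaard diagram. By untangling, $M$ is the union of two standard handlebodies of bounded geometry and small volume, glued by a map with small overlay. Draw the overlay in each triangle on a grid of small size, and round the corners. This makes the gluing map a diffeomorphism whose first ten derivatives, and those of its inverse, are small.

Interpolate linearly between the two boundary metrics across a collar, and scale up by a small factor. We obtain a metric $g_0$ with bounded geometry, small volume and $R\ge-6$. A uniform triangulation has a small subdivision containing the Heegaard surface and its discs, as does $T$. So the two are $\approx$ by Corollary \ref{co:common}. Choose the basis of $H^2$ to be represented by integral cocycles with exponential entries. Whitney forms and Cramer's rule show that $\Lambda(g_0)$ is exponential. Thus $g_0$ is controlled, and $T$ represents $[g_0]$.

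Apply Proposition \ref{pr:restart} repeatedly. Conclusion (2) can occur at most $\vol(g_0)/\epsilon$ times. Throughout, the volume decreases, the curvature bound is universal, and $\log\Lambda$ stays below a fixed polynomial. So the same polynomial bounds apply to every step, and $T$ represents $[g_{\mathrm{hyp}}]$.

By Mostow rigidity, the other triangulation $T'$ leads to an isometric metric. Hence $T\approx T'$, and Lemma \ref{lem:flux} gives $T\sim T'$. None of the polynomials involved depends on $M$.
\end{proof}

\begin{corollary}\label{co:main}
Two such triangulations have isomorphic subdivisions with at most $2^{p(n)}$ tetrahedra, for a universal polynomial $p$.
\end{corollary}

\begin{proof}
A Pachner move is realised by a homeomorphism which is affine on each of boundedly many convex pieces of each tetrahedron. A composite of $m$ moves is therefore affine on each cell of a subdivision into $n2^{O(m)}$ convex cells, each with $O(m)$ faces. Take the barycentric subdivision of this cell complex, and its image.
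\end{proof}

\end{document}
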